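\documentclass[pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathrm{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\begin{document}
\title{Proof of a Nonvanishing Complexity of the Sherrington-Kirkpatrick model\\ down to the Equilibrium Free Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It is proved that at every temperature below the transition a typical Sherrington-Kirkpatrick sample has exponentially many exact solutions of the Thouless-Anderson-Palmer equations, all satisfying Plefka's condition, at every free energy in an interval starting at the Parisi value $f_{eq}$. Their complexity is at least $[x_b/2-o(1)]\,\beta(f-f_{eq})$, where $x_b$ is the Parisi breakpoint. The result holds for all bond distributions with a finite fourth moment, including binary bonds. For Gaussian bonds the solutions constructed are nondegenerate saddles of index one.
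\end{abstract}
\maketitle

The landscape of a mean field glass is summarized by its \textit{complexity} $\Sigma(f)$, the exponential rate at which the number of stationary points of free energy $f$ grows with the size $N$. The \textit{quenched} complexity refers to a typical sample and the \textit{annealed} one to the average number. For the Sherrington-Kirkpatrick (SK) model \cite{sk} the landscape is the Thouless-Anderson-Palmer (TAP) free energy \cite{tap}
\[
\beta f(m)=-\frac{\beta}{2N}\sum_{ij}J_{ij}m_im_j-\frac{\beta^2}{4}(1-q)^2+\frac1N\sum_{i,\pm}\frac{1\pm m_i}{2}\ln\frac{1\pm m_i}{2},
\]
with $q=N^{-1}\sum_im_i^2$. Its stationary points solve
\begin{equation}\label{tap}
R_i(m)\equiv\operatorname{artanh}m_i+\beta^2(1-q)m_i-\beta\sum_jJ_{ij}m_j=0 .
\end{equation}
Let $N_s(f,\eta)$ be the number of solutions with $|f(m)-f|\le\eta$ which obey Plefka's condition \cite{p82}
\[
x_P\equiv1-\beta^2N^{-1}\sum_i(1-m_i^2)^2>0 .
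\]

Bray and Moore \cite{bm} calculated the annealed complexity, which is not the quenched one near the equilibrium free energy $f_{eq}$. Crisanti et al.\ \cite{clpr} proposed that the model may have no complexity at all. Plefka \cite{p03} supported this by simulations with binary bonds, in which the range of the free energies found shrinks like $N^{-1/3}$. Other work \cite{abm} interpreted the Bray-Moore solutions as pairs of a minimum and a saddle of index one.

The closest results are those of de Chirico and Leuzzi. They conjectured that no interval above $f_{eq}$ is devoid of states \cite{dl1}, and confirmed this at the temperatures they studied by a replica calculation for Gaussian bonds \cite{dl2}. That calculation is not rigorous. Rigorous work has dealt with annealed counts and rare samples \cite{fmm,bou} and with approximate solutions \cite{mon,cps}.

In this letter exact solutions are counted in typical samples, without replicas. Let $\zeta$ be the Parisi measure, $q_{EA}$ the top of its support and $x_b=\zeta([0,q_{EA}))$ the breakpoint. The main result is the following.

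\medskip\noindent
\textbf{Theorem.} \textit{Let $J$ be symmetric with $J_{ii}=0$, and let the $\sqrt NJ_{ij}$, $i<j$, be independent with a fixed law of mean zero, variance one and finite fourth moment. For every $\beta>1$ there are $f_1>f_{eq}$ and a function $\Sigma_*>0$ on $(f_{eq},f_1)$, independent of this law, such that for every $f$ in this interval and every $\eta>0$}
\begin{equation}\label{main}
\mathrm{Prob}\big\{N_s(f,\eta)\ge e^{N[\Sigma_*(f)-\eta]}\big\}\longrightarrow1 .
\end{equation}
\textit{As $f\downarrow f_{eq}$,}
\begin{equation}\label{slope}
\Sigma_*(f)=\big[\tfrac12x_b+o(1)\big]\,\beta\,(f-f_{eq}).
\end{equation}
\textit{The solutions may be required to have $x_P$ and $q-q_{EA}$ between two positive multiples of $\sqrt{f-f_{eq}}$. For Gaussian bonds their Hessian $\partial R_i/\partial m_j$ may also be required to have exactly one negative eigenvalue, and no eigenvalue in an $N$-independent neighborhood of zero.}
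\medskip

Thus the solutions with $x_P>0$ have a nonvanishing complexity throughout the spin glass phase, and the range of their free energies does not shrink. This includes the binary bonds and the temperature $T=0.2$ of \cite{p03}. For Gaussian bonds $f(m)\ge f_{eq}-o(1)$ holds with high probability for all $m$ with $q\ge q_{EA}$ \cite{cp}, so in this sector \textit{the lower edge of the complexity is exactly} $f_{eq}$. The theorem is a lower bound on the number of solutions. It makes no statement about the number of local minima.

The rest of the letter gives the proof. The solutions are sought around an ancestor state \cite{cps} lying slightly below $q_{EA}$ in the Parisi hierarchy, which is built by the incremental method of Subag and Montanari \cite{mon}. They are counted by a conditional second moment argument of the kind introduced in \cite{cond}, combined with concentration as in \cite{fr}. Gaussian comparison is applied to the Hessian as in \cite{cfm}. The new ingredients are the single-site law (\ref{mu}), the pair inequality (\ref{pair}) and the signature (\ref{sig}). Until the size $N$ enters, $c,C>0$ depend only on $\beta$, $\|\cdot\|$ is the $L^2$ norm, and $o,O$ refer to a parameter $t\to0$.

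The input is the \textit{Parisi solution}. Put $\gamma(s)=\zeta([0,s/\beta^2])$, $S=\beta^2q_{EA}$, $m=\tanh h$ and $p=1-m^2$. By \cite{tal},
\[
-\beta f_{eq}=\Phi(0,0)-\frac1{2\beta^2}\int_0^{\beta^2}s\gamma\,ds,\qquad
\partial_s\Phi+\tfrac12(\Phi''+\gamma\Phi'^2)=0,\qquad\Phi(\beta^2,h)=\ln2\cosh h .
\]
Theorem 1.1 of Lopatto \cite{lop} states that for every $\beta>1$ the support of $\zeta$ is $[0,q_{EA}]$ with $0<q_{EA}<1$, and that $\zeta$ consists of a density smooth on this closed interval and an atom of mass $1-x_b\in(0,1)$ at $q_{EA}$. The derivatives $\Phi^{(k)}$, $k\ge1$, are bounded \cite{ac}. The Feynman-Kac formula for the differentiated equation, which has bounded drift and potential, then gives inductively $\Phi''\ge cp$ and $|\Phi^{(k)}|\le C_kp$ for $k\ge2$.

For a Brownian motion $B$ let $dX_s=\gamma M_s\,ds+dB_s$, $X_0=0$, with $M_s=\Phi'(s,X_s)$. Put $\sigma_s=\Phi''(s,X_s)$ and $\chi_s=\E\sigma_s$. Then $dM=\sigma\,dB$ and $d\sigma=-\gamma\sigma^2ds+\Phi'''dB$. Optimality of $\zeta$ gives $\beta^2\E M_s^2=s$ on $[0,S]$ \cite{ac}, and hence
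\begin{equation}\label{marg}
\beta^2\E\sigma_s^2=1,\qquad\beta^2\dot\chi_s=-\gamma(s)\quad(s<S),\qquad2\E_S[m^2p^2]=x_bw,\qquad w\equiv\E_Sp^3 .
\end{equation}
Here $\E_S$ refers to $h=X_S$, and the third identity is the derivative of the first at $S^-$. With $I=\beta^{-2}\int_0^Ss\gamma\,ds$, It\^o's formula yields $\E\Phi(S,X_S)=\Phi(0,0)+I/2$ and $\E X_SM_S=S\chi_S+2I$. Therefore
\begin{equation}\label{feq}
\beta f_{eq}=\E_S\psi-\tfrac14\beta^2(1-q_{EA}^2),\qquad\psi(h)=\tfrac12hm-\ln2\cosh h .
\end{equation}

First the \textit{single-site law} of the solutions is specified. For small $t>0$ put
\[
\tau=c_*t^{3/2},\qquad c_*^2=\frac{x_b\,\E_S[p^3(4m^2+p)]}{3w(1-x_b)},\qquad s_1=S+\tau,\qquad s_0=s_1-t .
\]
Write $X=X_{s_0}$, and let $m_0,p_0,p_0'$ be the values of $m,p,p'$ at $X$. Let $\pi(h|X)$ be the conditional density of $X_{s_1}$ and $z=(h-X)/\sqrt t$. For $s>S$ the generator of $X_s$ is $\mathcal L=\frac12\partial_h^2+m\partial_h$. It maps $m^2$ to $p^2$, $p^2$ to $4m^2p^2-2p^3$, and $\psi$ to $-m^2/2$. The operator $\mathcal D=(m\partial_h-p)\mathcal L$ annihilates $1$, $h$ and $m$, while
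\[
\mathcal Dm^2=-p^2(4m^2+p),\qquad\mathcal D\psi=-\tfrac12m^2p .
\]
Let $\vartheta\ge0$ be smooth, equal to one on $[-1,1]$ and zero outside $[-2,2]$. Define $\mu(h|X)$ by
\begin{equation}\label{mu}
\int\phi\,\mu\,dh=\int\big[\phi-\epsilon\,p_0\,\vartheta(t^{1/20}z)\,\mathcal D\phi\big]\,\pi\,dh
\end{equation}
for test functions $\phi$, where $\epsilon$ is fixed by $\beta^2\E m^2=s_1$. By (\ref{marg}), $\beta^2\E M_{s_1}^2=s_1-\beta^2w(1-x_b)\tau^2+O(\tau^3)$, so $\epsilon\sim x_bt^3/3$. Positivity of $\mu$ is checked below.

From now on $h$ has the law $\mu(\cdot|X)$ given the path of $B$ up to $s_0$. A bar denotes this conditional average, and $\tilde v=v-\bar v$. Put $b=\beta^2-s_1=\beta^2\E p$. The perturbation does not change $\bar h$ or $\bar m$, so the following relations are exact:
\begin{equation}\label{exact}
\bar m=M_{s_0},\qquad\beta^2\E\tilde m^2=t,\qquad\beta^2\chi_{s_0}-b=\int_{s_0}^{s_1}\gamma\,ds,\qquad\bar h+b\bar m=X+\beta^2\chi_{s_0}\bar m .
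\end{equation}
Set $q=\E m^2=q_{EA}+\tau/\beta^2$, $x_P=1-\beta^2\E p^2$ and $\beta f_t=\E\psi-\frac14\beta^2(1-q^2)$. Continuing the diffusion from $S$ to $s_1$ changes (\ref{feq}) by $O(\tau^3)$ only, and the perturbation adds $\frac\epsilon2\E_S[m^2p^2]$ to leading order. Hence
\begin{equation}\label{ft}
x_P\sim2\beta^2w(1-x_b)\tau,\qquad\beta(f_t-f_{eq})\sim\tfrac1{12}wx_b^2t^3 .
\end{equation}

By Girsanov's formula $\pi=(2\pi t)^{-1/2}e^{-z^2/2+\Lambda(h)}$, where $e^\Lambda$ is the average of
\[
\exp\Big[\Phi(s_1,h)-\gamma(s_0)\Phi(s_0,X)-\int_{(s_0,s_1]}\Phi(s,X_s)\,d\gamma(s)\Big]
\]
over Brownian bridges from $X$ to $h$. The bridge fluctuations are centered and of size $\sqrt t$. Differentiation therefore shows that the derivatives of $\Lambda$ are bounded and that, for $k=2,3$,
\[
\Lambda^{(k)}(X)=\Gamma_k\,p^{(k-2)}(X)+O(t),\qquad\Gamma_k=k\int_0^1\lambda^{k-1}\gamma(s_0+\lambda t)\,d\lambda=x_b+O(\sqrt t).
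\]
Integration by parts in (\ref{mu}) shows that $\mu/\pi-1$ and its first two $z$-derivatives are uniformly $o(t)$, with leading term $\frac14\epsilon t^{-3/2}p_0'(z^3-3z)$. So $\mu>0$ and $\partial_z^2\ln\mu=-1+O(t)$. Moreover, uniformly in $X$,
\begin{equation}\label{exp}
\ln\mu=\text{affine}-\tfrac12(1-\Gamma_2tp_0)z^2+\big[\tfrac14x_b+o(1)\big]t^{3/2}p_0'z^3+O\big(t^2(1+|z|)^C\big),
\end{equation}
where the affine function of $z$ has slope $O(\sqrt t)$.

Define $d$ by $b+2d=\beta^2\E[\tilde h\tilde m]/t$, and put
\[
u=\frac{\beta\tilde m}{\sqrt t},\qquad g=\frac{\tilde h-d\tilde m}{\sqrt t},\qquad\theta=\E ug=\frac{b+d}{\beta},\qquad Y=g+\theta u=\frac{\tilde h+b\tilde m}{\sqrt t}.
\]
Around the ancestor the TAP equations will read $Ju=Y$. The law (\ref{mu}) has been chosen to make $g$ almost Gaussian:
\begin{equation}\label{gauss}
d=\tfrac12\Gamma_2t+o(t^{3/2}),\qquad D(g)=o(t^3).
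\end{equation}
Here $D(g)$ is the mean relative entropy of the conditional law of $g$ with respect to the standard normal law.

To see this, take any $d_0=\frac12\Gamma_2t+o(t^{3/2})$ and form $g_0$ with $d_0$ in place of $d$. The density of $h$ under which $g_0$ is a unit variance Gaussian with a suitable mean has the expansion (\ref{exp}), up to $o(t^{3/2})(1+|z|)^C$. Both densities have Gaussian tails and $\bar g_0=0$, so $D(g_0)=o(t^3)$. Talagrand's inequality \cite{t2} says that a variable of relative entropy $D$ is within $\sqrt{2D}$ in $L^2$ of a standard normal one. Gaussian integration by parts thus gives
\[
\E ug_0=\beta\E\frac{p}{1-d_0p}+o(t^{3/2})=\frac{b+d_0}{\beta}+o(t^{3/2}).
\]
The left side equals $(b+2d-d_0)/\beta$, which proves (\ref{gauss}).

Some consequences will be needed. Given $X$, let $\xi$ be the standard normal variable that is an increasing function of $h$, and write $g=\xi+\varphi$. Then $\|\varphi\|=o(t^{3/2})$. Caffarelli's contraction theorem \cite{caf}, used in both directions, gives $dz/d\xi=1+O(t)$ and so $d\varphi/d\xi=O(t)$. Write $u'=du/d\xi$ and $u=\U(g)$. Both $u'$ and $\U'=\beta p/(1-dp)$ are bounded and equal $\beta p_0+O(\sqrt t(1+|\xi|))$, and $\U''=O(\sqrt t)$. Let $n_k$ be the squared norm of the $k$th Hermite component of $u$ in $\xi$. Since $u=\beta p_0\xi+\frac12\beta\sqrt t\,p_0'(\xi^2-1)+O(t)$ in $L^2$,
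\begin{equation}\label{herm}
\sum_{k\ge1}n_k=1,\qquad ct\le n_2\le\sum_{k\ge2}n_k\le\E u'^2-1\le Ct .
\end{equation}
Finally put $\varpi=\E\varphi u=\theta-\E u'$. Expanding $\theta=\E g\,\U(g)$ around $\xi$ gives $\theta=\E\U'(g)+2\varpi+O(\sqrt t\,\|\varphi\|)$. As $x_P=o(t)$, this means
\begin{equation}\label{varpi}
2\varpi=-\beta wd^2+o(t^2).
\end{equation}

Next the \textit{exponents of the first two moments} are compared. With $\mathcal S$ denoting conditional differential entropy, the first one will be
\begin{equation}\label{sig1}
\Sigma_t=\mathcal S(h|X)-\tfrac12\ln(2\pi t)-\tfrac12\E g^2-\tfrac12\theta^2+\frac{b^2}{2\beta^2}=F(d)-D(g)\sim\tfrac1{24}wx_b^3t^3 .
\end{equation}
The second form follows by a change of variables, with
\[
F(a)=\E[-\ln(1-ap)-ap]-\frac{a^2}{2\beta^2}=-\frac{x_Pa^2}{2\beta^2}+\frac{a^3}3\E p^3+O(a^4).
\]
Now let $h_1,h_2$ both have the law $\mu(\cdot|X)$, coupled in any way. Put $r=\E u_1u_2$, $\omega=\sqrt{1-r^2}$, and $v^\perp=(v_2-rv_1)/\omega$ for any quantity $v$. Assume
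\begin{equation}\label{ass}
0\le r<1,\qquad\E u_1g_2=\E u_2g_1,\qquad\|Y^\perp\|\le5 ,
\end{equation}
and define
\[
j=\frac{\E u_1g_2-\theta r}{\omega^2},\qquad y=\frac{g_2-rg_1-j(u_1-ru_2)}{\omega}=Y^\perp-(\theta-rj)u^\perp-j\omega u_1 .
\]
One has $\E Y^\perp u^\perp=2(\theta-rj)$ and $\E Y^\perp u_1=j\omega$, so $|j|\le C$. The claim is that for small $t$ all such couplings satisfy
\begin{equation}\label{pair}
\Sigma_c\equiv\mathcal S(h_2|X,h_1)-\tfrac12\ln(2\pi t\omega^2)-\tfrac12\E y^2-\tfrac12(\theta-rj)^2+\frac{b^2}{2\beta^2}\le\Sigma_t .
\end{equation}
Averaging a coupling with its mirror image can only raise the entropy and leaves the other terms unchanged. The coupling may therefore be taken symmetric.

Consider first $r\le r_0$, with $r_0$ a small constant. Put $\hat y=y-\varphi^\perp$, and let $\K$ be the mean relative entropy of $\hat y$, given $(X,h_1)$, with respect to the standard normal law. As $\xi+rju$ is increasing in $\xi$, a change of variables gives
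\begin{equation}\label{id}
\Sigma_c-\Sigma_t=-\K-\E\ln(1+rju')+\theta rj-\tfrac12r^2j^2+\tfrac12(\E g^2-1)-\tfrac12\E(y^2-\hat y^2).
\end{equation}
By Talagrand's inequality $\hat y=Z+e$, where $Z$ is standard normal and independent of $(X,h_1)$, and $\|e\|^2\le2\K$. Thus
\begin{equation}\label{shift}
\xi_2=(r\xi_1+\omega Z)+j(u_1-ru_2)+\omega e .
\end{equation}
Mehler's formula then gives $r=\E u_1u_2=\sum_kn_kr^k+j\Theta+O(\sqrt\K)$. Here $\Theta$ is the mean of $u_1(u_1-ru_2)$ times a difference quotient of $u$, so $\Theta=\beta^3w+O(r+\sqrt t)$. By (\ref{herm}),
\begin{equation}\label{j}
j=j_*+O(\sqrt\K),\qquad ctr\le j_*\le Ctr .
\end{equation}
In the same way (\ref{shift}) gives
\begin{align*}
\E\varphi_1u_2&=r\varpi+O\big(\|\varphi\|(r\sqrt t+|j|+\sqrt\K)\big),\\
\E\varphi_1\varphi_2&=O\big(r\|\varphi\|^2+t\|\varphi\|(|j|+\sqrt\K)\big),\\
\E\varphi_1(\xi_2-r\xi_1)&=j\E\varphi_1(u_1-ru_2)+O(\|\varphi\|\sqrt\K).
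\end{align*}
By symmetry of the coupling,
\begin{align*}
\omega^2(\E\hat y\varphi^\perp-\E\xi\varphi)&=-2r\E\varphi_1(\xi_2-r\xi_1)-j\big[(1+r^2)\E\varphi_1u_2-2r\varpi\big],\\
\omega^2(\|\varphi^\perp\|^2-\|\varphi\|^2)&=2r(r\|\varphi\|^2-\E\varphi_1\varphi_2).
\end{align*}
Insert these relations in (\ref{id}), expand the logarithm and use (\ref{herm}). The result is
\[
\Sigma_c-\Sigma_t\le-\K+2rj\varpi+C(tr^2j^2+|rj|^3)+C\|\varphi\|\big[(r+|j|)\sqrt\K+r|j|\sqrt t+j^2+r^2\|\varphi\|\big].
\]
By (\ref{varpi}), (\ref{j}) and $|j|\le C$, the right side is at most $-\K-ct^3r^2+[Cr_0^2+o(1)](\K+t^3r^2)$. This is not positive for small $r_0$ and $t$.

Now let $r\ge r_0$ and put $d'=d-\beta rj$. Up to a function of $(X,h_1)$, $y$ equals $(h_2-d'm_2)/(\omega\sqrt t)$. Let $\K$ now refer to $y$. For $d'<1$ a change of variables gives
\begin{equation}\label{id2}
\Sigma_c=F(d')-\K .
\end{equation}
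Since $F\le0$ on the negative axis, this settles $d'\le0$.

For $d'\ge d_1$, with any fixed $d_1>0$, put $a=d'p_0$ and
\[
y_*=\frac{(1-a)y+a\,d'u^\perp/\beta}{\sqrt{1-2a+2a^2}},\qquad\text{so that}\qquad\E y_*^2\le\E y^2+d'^2/\beta^2 .
\]
On $|h_2-X|\le t^{1/4}$ one has $\omega\sqrt t\,\partial y_*/\partial h_2=\sqrt{1-2a+2a^2}+o(1)$. Bound the entropy there by comparison with the normal density of $y_*$. The complement has probability $o(1)$. It contributes at most $o(1)$, by the Gaussian entropy bound for $\tilde h^\perp/\sqrt t$, whose norm is bounded by (\ref{ass}). Hence
\[
\Sigma_c\le\E\big[-\tfrac12\ln(1-2a+2a^2)-a\big]+o(1)<0,
\]
because $1-2a+2a^2>e^{-2a}$ for $a>0$.

There remains $0<d'<d_1$, where $|j|$ is small. Write again $y=Z+e$, and put $u^0=[\U(rg_1+\omega Z)-r\U(g_1)]/\omega$. With a difference quotient $\U'_*$ of $\U$,
\[
u^\perp-u^0=\U'_*\,[\,j(\omega u_1-ru^\perp)+e\,].
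\]
In $L^4$ one has $\U'_*=\beta p_0+O(\sqrt t)$ and $u^0=\beta p_0Z+O(\sqrt t)$. This is uniform in $r$ because $1-r\le\omega$. Also $\partial u^0/\partial g_1=O(\sqrt t(|Z|+|g_1|))$, so $g_1$ can be replaced by $\xi_1$ in $u^0$ with an error $o(t)$. Mehler's formula multiplies the $k$th Hermite weight by $(1+r^2-2r^{k+1})/\omega^2$, and gives $\|u^0\|^2\ge1+r^2n_2-o(t)$. Therefore
\[
1=\|u^\perp\|^2\ge\|u^0\|^2+2\E u^0(u^\perp-u^0)\ge1+ct-2\beta^3w\,rj-C\big(|j|\sqrt t+j^2+\sqrt\K\big).
\]
If $d_1$ is small, then either $rj\ge c't$ or $\K\ge c'(t+|j|)^2$, for some $c'>0$. In the first case $F(d')\le F(d)-ct^3<\Sigma_t$. In the second $F(d')\le C(t+|j|)^3\le\K$. With (\ref{id2}) this completes the proof of (\ref{pair}).

Next the \textit{curvature} at the solutions is analyzed, still on the level of one site. Divide $[0,s_0]$ into $K$ intervals of length $\delta$ and put
\[
G_k=\frac{B_{(k+1)\delta}-B_{k\delta}}{\sqrt\delta},\qquad U_k=\beta\,\frac{M_{(k+1)\delta}-M_{k\delta}}{\sqrt\delta},\qquad\Z v=\sum_{k=0}^{K-2}\E[vU_k]\,G_{k+1}.
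\]
Both families are orthonormal. Unit vectors in their spans have fourth moments bounded independently of $K$, by Burkholder's inequality. Let $P$ project on $U_0,\dots,U_{K-2}$. The Hessian will be reduced to the form
\[
\Q(v)=\E[v^2/p]+b\|Pv\|^2+b(\E vu)^2-2\beta\E[v\Z v]-2\beta\,\E[vu]\,\E[vg]-2\beta^2(\E vm)^2 .
\]
The claim is that for small $t$ there are $\kappa_1>0$ and $\hat v$, independent of $K$, such that for all large $K$
\begin{equation}\label{sig}
\Q(v)\ge\kappa_1\E[v^2/p]\quad\text{whenever }\E vu=0,\qquad\Q(\hat v)\le-\kappa_1 .
\end{equation}

For the first part it suffices to take bounded $v$. Let $v_s$ be the Brownian martingale ending at $\bar v$, with $dv_s=\nu_s\,dB_s$, and put $A_s=\beta^2\E v_sM_s$. Regard $\sigma$ as a function of time and magnetization, with derivatives $\sigma_m,\sigma_{mm}$ in the latter. With $\mathcal G=\partial_s+\frac12\sigma^2\partial_m^2$ and $\ell=\sigma(\sigma_{mm}+2\gamma)$, the equation $\mathcal G\sigma=-\gamma\sigma^2$ and its derivatives give
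\[
\partial_s\sigma=-\tfrac12\sigma\ell,\qquad\mathcal G\sigma_m=-\sigma_m\ell,\qquad\mathcal G(\sigma^2\sigma_{mm})=-\sigma\ell^2-2\gamma\,\mathcal G(\sigma^2).
\]
Both $\sigma_m$ and $\ell$ are bounded. Put $\hat\nu=\nu-v_s\sigma_m$. The drift of $v_s^2/\sigma$ is $\hat\nu^2/\sigma+\gamma v_s^2$, and by (\ref{marg})
\[
\frac{d}{ds}\E[v_s\sigma_m]=\E[\hat\nu\ell]-\frac{2\gamma\dot A}{\beta^2},\qquad\frac d{ds}\E[\sigma^2\sigma_{mm}]=-\E[\sigma\ell^2].
\]
Define $\mathcal P_s=\E[v_s^2/\sigma]+2A\,\E[v_s\sigma_m]-A^2\E[\sigma^2\sigma_{mm}]$ and $\Psi=\E[v_s\sigma_m]-A\,\E[\sigma\ell]$. Then $\mathcal P_0\ge0$ and
\[
\dot{\mathcal P}=\E\frac{(\hat\nu+A\sigma\ell)^2}{\sigma}+\gamma\E v_s^2+2\dot A\Psi\ge\frac{(\E\nu-\Psi)^2}{\chi}+\gamma\E v_s^2+2\dot A\Psi .
\]
On the other hand $2\beta\E[v\Z v]=2\int a_s\E\nu_s\,ds$. Here $a_s$ is the mean of $\dot A$ over the interval preceding the one that contains $s$, and is zero on the first interval. Use
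\[
2a\,\E\nu\le\chi a^2+(\E\nu-\Psi)^2/\chi+2a\Psi .
\]
One has $\int_0^sa^2\le\beta^2\E v_s^2$ and $\int_0^{s_0}a^2=\beta^2\|Pv\|^2$, so integration by parts gives $\int\chi a^2\le\beta^2\chi_{s_0}\|Pv\|^2+\int\gamma\E v_s^2$. Further $|\int_0^s(a-\dot A)|\le C\sqrt\delta\,\|\bar v\|$, while the supremum and the total variation of $\Psi$ are at most $C\|\bar v\|$. Consequently
\begin{equation}\label{anc}
2\beta\E[v\Z v]\le\mathcal P_{s_0}+\beta^2\chi_{s_0}\|Pv\|^2+C\sqrt\delta\,\|\bar v\|^2 .
\end{equation}

Let $\E vu=0$, so that $A\equiv A_{s_0}=\beta^2\E vm$. Split off $\bar vp/\bar p$ from $v$, and apply the Cauchy-Schwarz inequality to the product of the remainder with $\tilde m$. Together with (\ref{anc}) and (\ref{exact}) this gives
\begin{equation}\label{low}
\Q(v)\ge\E[\mathsf d\,\bar v^2]+\frac{\big(\E[\bar v\,\overline{p\tilde m}/\bar p]\big)^2}{\E[p\tilde m^2]}-\frac{2A^2}{\beta^2}-2A\,\E[\bar v\sigma_m]+A^2\E[\sigma^2\sigma_{mm}]-C\sqrt\delta\,\|\bar v\|^2,
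\end{equation}
where $\mathsf d=1/\bar p-1/\sigma_{s_0}-\int_{s_0}^{s_1}\gamma\,ds$.

To bound $\mathsf d$, first use $\pi$ in place of $\mu$, and apply the drift formula to the martingale $v^*_s$ on $[s_0,s_1]$ that ends at $p/\bar p$. This gives $\mathsf d\ge\int\gamma\operatorname{Var}(v^*_s|X)\,ds$. Since $v^*_s=1-2m_0(X_s-X)+O(t)$ in $L^2$, the integral is at least $\max(0,ct^2\bar m^2-Ct^3)$. Passing from $\pi$ to $\mu$ raises $1/\bar p$ by at least $ct^3p_0$. Hence $\mathsf d\ge ct^2(\bar m^2+t)$.

The other terms are expanded with $\hat p=1-\bar m^2$. The equation for $\partial_s\sigma$, integrated back from $S$, gives $\sigma_{s_0}=\hat p-(1-x_b)(t-\tau)\hat p^2+O(t^2\hat p)$. The remainder is even and obeys the same bound after differentiation in the field. Thus
\begin{align*}
\sigma_m&=-2\bar m+4(1-x_b)(t-\tau)\bar m\hat p+O(t^2|\bar m|),\\
\E[\sigma^2\sigma_{mm}]&=-2/\beta^2+4(1-x_b)^2(t-\tau)w+O(t^2).
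\end{align*}
From $\overline{p\tilde m}=-2\bar m\,\overline{\tilde m^2}-\overline{\tilde m^3}$ and (\ref{exp}),
\[
\overline{p\tilde m}/\bar p=-2t\bar m\hat p+O\big(t^2(|\bar m|+\sqrt t)\big),\qquad\E[p\tilde m^2]=tw+O(t^2).
\]
With $A'=\E[\bar v\bar m\hat p]$ and $\mathsf n^2=\E[\bar v^2(\bar m^2+t)]$, Eq.~(\ref{low}) becomes
\[
\Q(v)\ge ct^2\mathsf n^2+\frac4w\Big[(t-\tau)\big(A'-(1-x_b)wA\big)^2+\tau A'^2\Big]-Ct^2(|A|+|A'|)\,\mathsf n-C\sqrt\delta\,\|\bar v\|^2 .
\]
The square bracket is at least $c\tau(A^2+A'^2)$, and $\tau\gg t^2$. So $\Q(v)\ge ct^3\|\bar v\|^2$ for large $K$. Combining this with the trivial bound $\Q(v)\ge\E[v^2/p]-C\|\bar v\|^2$ proves the first part of (\ref{sig}).

For the second part put $[v,v']=\E\big[\overline{pvv'}-\overline{pv}\;\overline{pv'}/\bar p\big]$. Take $\hat v=p\,(h+\lambda m+\lambda_0(X))$, with $\lambda_0$ and the constant $\lambda$ fixed by $\bar{\hat v}=0$ and $\E\hat v\tilde m=t/\beta^2$. Then
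\[
\Q(\hat v)=\E\tilde h\tilde m-[h,h]+\lambda^2[m,m]-\frac{2t^2}{\beta^2},\qquad\lambda=\frac{t/\beta^2-[h,m]}{[m,m]} .
\]
By (\ref{exp}) the conditional variance of $h$ is $V=t(1+x_btp_0)+o(t^2)$ and its third cumulant is $k_3=\frac32x_bt^3p_0'+o(t^3)$. Higher cumulants are $o(t^3)$. Let $\check p$ be $p$ convolved with a Gaussian of variance $V$, evaluated at $\bar h$. Since $p''=4p-6p^2$, one has $(\ln\check p)''=-2\check p-2Vp''+O(t^2)$. Moreover $\E\check p^2=\beta^{-2}-2x_bwt+o(t)$ and $\E_S[pp'']=2(x_b-1)w$. The cumulant expansion gives
\begin{align*}
\E\tilde h\tilde m-[h,h]&=-\E\big[V^2\check p\,(\ln\check p)''+\tfrac12k_3p_0'\big]+o(t^3)=\frac{2t^2}{\beta^2}+\big(4x_b-4-\tfrac32x_b^2\big)wt^3+o(t^3),\\
[h,m]&=\E[Vp^2]+t^2\E_S[pp''-p'^2]+o(t^2)=\frac t{\beta^2}+(x_b-2)wt^2+o(t^2),
\end{align*}
and $[m,m]\sim wt$. Thus $\lambda\sim(2-x_b)t$ and $\Q(\hat v)\sim-\frac12x_b^2wt^3$, which completes (\ref{sig}).

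Now $t$ is fixed and the \textit{system of $N$ spins with Gaussian bonds} is considered. Constants may depend on $t$ but not on $K$, and $o(1)$ refers to $N\to\infty$. Write $\langle v,v'\rangle=N^{-1}\sum_iv_iv_i'$, with norm $\|\cdot\|$, and $v\otimes v'=vv'^T/N$. Single-site symbols also denote the corresponding vectors and matrices. Adding a diagonal of norm $o(1)$ makes $J$ a GOE matrix. For a unit vector $u$ the density of $Ju$ at $Y$ is
\begin{equation}\label{dens}
2^{-1/2}(2\pi)^{-N/2}\exp\big[-\tfrac N2\|Y\|^2+\tfrac N4\langle u,Y\rangle^2\big],
\end{equation}
and given $Ju$ the compression of $J$ to the complement of $u$ is again GOE.

The ancestor is built from $N$ independent Brownian paths as follows. The vector $G_0$ and the bridges inside all intervals are drawn independently of $J$. Given $JU_0,\dots,JU_{k-1}$, the part of $JU_k$ orthogonal to $U_0,\dots,U_{k-1}$ is within $o(1)$ of a new independent standard Gaussian vector, which is taken as $G_{k+1}$. The symmetry of $J$ and the law of large numbers give inductively
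\[
JU_k=G_{k+1}+\E[U_kG_k]\,U_{k-1}+o(1)=(\Z+\Z^*)U_k+o(1),
\]
with $U_{-1}=0$. Up to $o(1)$ in operator norm, therefore,
\begin{equation}\label{dec}
J=\Z+\Z^*+J^\circ,\qquad J^\circ=(1-P)\tilde J(1-P),
\end{equation}
where $\tilde J$ is GOE and independent of the paths. For the moment $J$ is identified with this expression. Summation over $k$ gives $\beta J\bar m=B_{s_0}+\beta^2\int\chi\,dM+O(\sqrt\delta)$. Integrating by parts and using (\ref{marg}) and (\ref{exact}), one finds that
\begin{equation}\label{r0}
R_0\equiv\bar h+b\bar m-\beta J\bar m\qquad\text{satisfies}\qquad\|R_0\|\le C\sqrt\delta .
\end{equation}

Fix the paths. Call $h\in\mathbb R^N$ \textit{typical} if the empirical law of $(X_i,h_i)$, the quantity $N^{-1}\sum_i\ln\mu(h_i|X_i)$, and the finitely many empirical moments used below are within $o(1)$ of their values under $\mu$. If this tolerance decays slowly, the typical set has volume $e^{N\mathcal S(h|X)+o(N)}$. For typical $h$,
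\begin{equation}\label{res}
R(m)=R_0+\sqrt t\,(Y-J^\circ u)+o(1).
\end{equation}
Condition on a value of $J^\circ u$ within a small distance $\eta$ of $(1-P)Y$. Then
\[
J^\circ=u\otimes g+g\otimes u+\hat P\hat J\hat P+O(\eta),
\]
where $\hat J$ is GOE and $\hat P$ projects on the complement of $u,U_0,\dots,U_{K-2}$. Put $H(p^*)=\operatorname{diag}(1/p^*)+b-\beta J-2\beta^2m\otimes m$. There are $\kappa,\rho,L>0$, independent of large $K$ and small $\eta$, such that the following hold with conditional probability at least $1/2$.
\begin{enumerate}
\item[(a)] $H(p^*)\ge\kappa$ on the complement of $u$, for all $p^*\in(0,1]^N$ with $\|p^*-p\|\le3\rho$.
\item[(b)] $\langle v,H(p)v\rangle\le-\kappa$ for some $v$ with $\langle u,v\rangle=1$, $|v_i|\le L$, and $v_i=0$ where $p_i<1/L$.
\item[(c)] $N^{-1}\ln|\det\partial R/\partial h|\ge b^2/2\beta^2-C\eta$, and the operator norm of $J^\circ$ is at most $5$.
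\end{enumerate}

To prove (a), minimize jointly over $p^*$ and unit vectors $v\perp u$. By the Sudakov-Fernique inequality and Gaussian concentration, a lower bound up to $o(1)$ results if $\langle\hat Pv,\hat J\hat Pv\rangle$ is replaced by $2\alpha\langle Z,v\rangle$, where $\alpha=\|\hat Pv\|$ and $Z$ is a standard Gaussian vector. Complete the square with $v^\sharp=v-\beta\alpha p^*Z$. Up to $O(\sqrt\rho+\eta)$ the quantity to be minimized is $\Q(v^\sharp)$, with empirical averages and with $p^*$ in place of $p$. Also $\langle u,v^\sharp\rangle=O(\rho)$, and
\[
\|v^\sharp\|\ge1-\sqrt{1-x_P}-O(\sqrt\rho)>0 .
\]
Passing to $v^\sharp\sqrt{p/p^*}$ restores $p$ in the diagonal term. By the fourth moment bounds, it changes the other terms by at most $C\sqrt\rho$ times the diagonal term. Finally (\ref{sig}) is a statement on a finite rank perturbation of $\E[v^2/p]$. It depends continuously on a finite Gram matrix, and so carries over to empirical averages. This gives (a) for small $\rho$.

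The same comparison without the finite rank terms shows that $\mathsf T_\lambda=1+\sqrt p\,(\lambda^2b-\lambda\beta\hat J)\sqrt p\ge c$ for $0\le\lambda\le1$. By Pastur's equation \cite{pas}, the resolvent $\sqrt p\,\mathsf T_\lambda^{-1}\sqrt p$ acts between fixed vectors like $(1/p+\lambda^2b-\lambda^2\beta^2\mathsf g)^{-1}$, where $\mathsf g$ is its normalized trace. The solution continuous from $\lambda=0$ is $\mathsf g=\E p$, which stays a simple root because $x_P>0$. One recovers the known facts \cite{p82,fmm} that $\mathsf T_1^{-1}$ acts between fixed vectors like the identity, and that
\[
N^{-1}\ln\det\mathsf T_1\to\int_0^1(2\lambda b\mathsf g-\lambda\beta^2\mathsf g^2)\,d\lambda=\frac{b^2}{2\beta^2}.
\]
Hence $v=\tilde m+\sqrt p\,\mathsf T_1^{-1}[(\hat v-\tilde m)/\sqrt p\,]$ satisfies $\langle v,H(p)v\rangle=\Q(\hat v)+O(\eta)$ and $\langle u,v\rangle=\sqrt t/\beta+o(1)$. Approximate $\mathsf T_1^{-1}$ by a polynomial in $\mathsf T_1$, and the vector in square brackets by a bounded one. The coordinates of $v$ then have bounded fourth moments, so truncation and normalization give (b).

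By (a), (b) and interlacing, every $H(p^*)$ in (a) has exactly one negative eigenvalue and a bounded inverse. For the negative direction one sets $v_i=0$ where $|p^*_i-p_i|>\sqrt\rho$, and decreases $\rho$ if necessary. In particular $\sqrt p\,H(p)\sqrt p$ has a bounded inverse. It differs from $\mathsf T_1$ by a bounded finite rank matrix and $O(\eta)$, which gives the determinant in (c). The norm bound follows from the form of $J^\circ$.

For $m',m''$ within $\rho$ of $m$, the mean value theorem gives $R(m')-R(m'')=[H(p^*)+O(\rho)](m'-m'')$ with $\|p^*-p\|\le3\rho$. For small $\rho$, therefore,
\begin{equation}\label{inj}
\|R(m')-R(m'')\|\ge c\,\|m'-m''\| .
\end{equation}

The \textit{counting} can now be carried out. Call a typical $h$ \textit{good} if $\|J^\circ u-(1-P)Y\|\le\eta$ and (a)--(c) hold. Put
\[
\mathcal N=e^{Nb^2/2\beta^2}\,\frac{\mathrm{Vol}\{h\text{ good}\}}{\mathrm{Vol}\{\|h\|\le\eta\sqrt t\}} .
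\]
Let $o_\eta$ denote terms that vanish when $N\to\infty$ and then $\eta\to0$. By (\ref{dens}) and (\ref{sig1}), $\E\mathcal N\ge e^{N(\Sigma_t-o_\eta)}$. By (\ref{res}) and (\ref{inj}), $R$ maps the good points within distance $\rho$ of a given good $m$ injectively into a ball of radius $\eta\sqrt t+o(1)$. By (c), they contribute at most $e^{No_\eta}$ to $\mathcal N$.

The mean of $r=\langle u_1,u_2\rangle$ over pairs of good points is nonnegative. The pairs with $r\ge-\eta$ thus carry at least a fraction $\eta/3$ of $\mathcal N^2$. Among these, the pairs closer than $\rho$ contribute at most $e^{No_\eta}\mathcal N$. For the others $\omega$ is bounded below. Apply (\ref{dens}) first to $u_1$, and then to $u^\perp$ on the complement of $u_1$, where the tolerance is $\eta/\omega$. The second Gaussian exponent is
\[
-\tfrac12\|Y^\perp\|^2+\tfrac12j^2\omega^2+(\theta-rj)^2=-\tfrac12\|y\|^2-\tfrac12(\theta-rj)^2 .
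\]
Sanov's theorem for $(X_i,h_{1i},h_{2i})$ now bounds the mean contribution of these pairs by $\exp N(\Sigma_t+\sup\Sigma_c+o_\eta)$. By Markov's inequality the bound also holds given the paths, with probability tending to one. The supremum may be restricted to couplings obeying (\ref{ass}). Indeed, the symmetry and the norm bound of $J^\circ$ enforce (\ref{ass}) as $\eta\to0$. Couplings with given marginals form a compact set, on which the overlaps are continuous and the entropy is upper semicontinuous.

From (\ref{pair}) and $\Sigma_t>0$ one gets $\E\mathcal N^2\le e^{No_\eta}(\E\mathcal N)^2$. By the Paley-Zygmund inequality, with probability at least $e^{-No_\eta}$ there are $e^{N(\Sigma_t-o_\eta)}$ good points $m$ at mutual distances at least $\rho$. By Gaussian isoperimetry, with probability tending to one the actual bond matrix is within $o_\eta$ in operator norm of a matrix with this property. For the actual matrix, (a), (b) and (\ref{inj}) persist with smaller constants, and $\|R(m)\|\le C\sqrt\delta+o_\eta$ by (\ref{r0}) and (\ref{res}).

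Take $K$ large and then $\eta$ small, and minimize $\|R\|$ over the ball of radius $\rho/3$ around each of these points. By (\ref{inj}) and the divergence of $R$ at $|m_i|=1$, the minimum is interior. The Hessian is invertible there, so the minimizer is an exact solution of (\ref{tap}). It has index one and lies within $C\|R(m)\|$ of $m$. Every solution satisfies
\begin{equation}\label{fsol}
\beta f=N^{-1}\sum_i\psi(h_i)-\tfrac14\beta^2(1-q^2),
\end{equation}
and $\|h\|\le C$ when $J$ has bounded norm. As $\psi$ grows linearly, the free energies are arbitrarily close to $f_t$. Likewise $q$ and $x_P$ are close to their values under $\mu$. The function $f_t$ is continuous in $t$, so by (\ref{ft}) it takes every value $f$ in an interval $(f_{eq},f_1)$. Put $\Sigma_*(f)=\Sigma_t$ for such a $t$. The ratio of (\ref{sig1}) and (\ref{ft}) gives (\ref{slope}). This proves the theorem for Gaussian bonds.

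Finally \textit{general bonds} are treated. Increase $L$ so that $|u_i|\le L$, and fix a radius $\rho'$ much smaller than $\rho$ and $L^{-2}$. Consider triples $(m,u,v)$ with $m_i\in(-1,1)$, $|u_i|,|v_i|\le2L$, $\|u\|\le2$, $\langle u,v\rangle\ge3/4$, and $v_i=0$ where $p_i<1/2L$. Define their score as
\[
\inf_{\|\Delta\|=\rho'}\big\langle R(m+\Delta),\,\Delta-2\lambda v\big\rangle,\qquad\lambda=\langle u,\Delta\rangle ,
\]
where $m+\Delta$ lies in the open cube. For any bonds, a positive score implies a solution within $\rho'$ of $m$. Indeed, on the sphere no convex combination of $R$ and the invertible linear field $\Delta-2\lambda v$ vanishes. Near a face $|m_i+\Delta_i|=1$ their $i$th components have the same sign. So $R$ has nonzero Brouwer degree.

For Gaussian bonds, $K$ large and $\eta$ small, the points found above have score at least $c\rho'^2$, with $v$ taken from (b). This follows from (a), (b) and
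\[
\langle\Delta-2\lambda v,H(p^*)\Delta\rangle=\langle\Delta-\lambda v,H(p^*)(\Delta-\lambda v)\rangle-\lambda^2\langle v,H(p^*)v\rangle .
\]
Where $|\Delta_i|>\sqrt{\rho'}$, the diagonal term on the left is positive, so $p_i^*$ may first be raised to $\max(p_i^*,p_i)$. Elsewhere $|p_i^*-p_i|\le2\sqrt{\rho'}$. Thus (b) applies to the last term. The bound survives rounding $h,u,v$ to a fine grid.

Admit only the at most $e^{C'N}$ grid triples for which $\|h\|\le C$ and the empirical law of $h$ is close to its law under $\mu$. Divide the cube into product cells of side less than $\rho/2$, and put
\[
\Xi(J)=\frac1N\ln\sum_{\text{cells}}\exp\Big[\Omega N\max_{m\in\text{cell}}\min(c\rho'^2,\text{score})\Big],
\]
where the maximum is over admitted triples. The Gaussian points lie in different cells. For any fixed $\Omega$ and Gaussian bonds, therefore, $\Xi\ge\Sigma_t+\Omega c\rho'^2-o_\eta$ with probability tending to one.

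The bonds enter $\Xi$ only through terms $\langle m',Jv'\rangle$ with bounded coordinates, and $J$ has bounded norm with probability tending to one, by the fourth moment assumption. With arbitrarily small error one may thus round $m'$ and $v'$ in these terms, and replace the maxima and minima by logarithms of sums of exponentials. The first three derivatives of the smoothed $\Xi$ in any one $J_{ij}$ are $O(1/N)$. Replacing the bonds one at a time \cite{ch} changes the mean of a smooth test function of it by $O(N^2N^{-3/2}N^{-1})\to0$. So the lower bound on $\Xi$ holds for general bonds.

For large $\Omega$ the cells without a positive score are negligible in $\Xi$. Hence at least $e^{N(\Sigma_t-o_\eta)}$ cells contain a triple of positive score. Since $h$ has a density, only a small fraction of the coordinates of an admitted $m$ lie within $\sqrt{\rho'}$ of a cell boundary. One solution can therefore serve at most $e^{N\iota}$ cells, where $\iota\to0$ with $\rho'$ and the tolerance on the empirical law. The values of $f$, $q$ and $x_P$ follow as before from (\ref{fsol}). This completes the proof of (\ref{main}).

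Some points need a comment. The solutions constructed for Gaussian bonds satisfy $x_P>0$ but have one unstable collective mode. Such solutions do not attract the relaxational dynamics of \cite{p03}, so the theorem does not conflict with the data reported there. They also differ from the pairs with a zero mode counted in \cite{dl2}, since their Hessian has a gap. The slope in (\ref{slope}) is half the value $\beta x_b$ obtained by extrapolating the exponential distribution of pure state free energies \cite{mpv} to extensive differences. No matching upper bound is proved here, and the free energy at which the normalized density of states concentrates is not determined.

In summary, the quenched TAP complexity of the SK model is positive immediately above the Parisi free energy and grows at least linearly from there. This holds at every temperature of the spin glass phase, for Gaussian and binary bonds alike.

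\end{document}
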